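\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,hyperref}
\setlist[enumerate]{label=\rm{(\roman*)}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\oX}{\overline X}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\sH}{\mathsf H}
\newcommand{\sV}{\mathsf V}
\newcommand{\sW}{\mathsf W}
\newcommand{\sE}{\mathsf E}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
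\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title{Computable Quantum Unique Ergodicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The arithmetic quantum unique ergodicity theorem of Lindenstrauss and Soundararajan says that the mass of Hecke--Maass forms equidistributes as the eigenvalue grows. Its proof passes through a measure classification and gives no rate. We show that the theorem is effective. We give an algorithm which, for the modular surface or a compact quaternionic surface and for any $\eps>0$, outputs an eigenvalue beyond which every Hecke--Maass form is $\eps$-equidistributed. The result is unconditional and has no exceptional forms. The rate is computable, but we do not obtain it in closed form. The proof has a global step, in which convex duality turns a uniqueness theorem into an algorithm, and a local step, in which recurrence, entropy, and tightness are replaced by a computable list of linear inequalities.
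\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Measure rigidity is one of the main routes by which ergodic theory enters number theory. A sequence of arithmetic objects is turned into a sequence of measures, every limit is shown to have some invariance, and a classification theorem identifies the limit. The method usually gives no way to tell how far along the sequence one must go. This article concerns that question for one of its best known applications.

By the quantum ergodicity theorem \cite{Sh74,Ze87,CdV85}, most Laplace eigenfunctions on a compact hyperbolic surface equidistribute. Rudnick and Sarnak \cite{RS94} conjectured that all of them do. Lindenstrauss \cite{Li06} proved this for Hecke--Maass forms on compact congruence surfaces, using an entropy bound obtained with Bourgain \cite{BL03}. On the modular surface his proof allowed mass to escape into the cusp, and Soundararajan \cite{So10} ruled this out. These theorems come with no rate of convergence, and finding one is a well-known problem; see \cite{Sa11,BHMWW24}.

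The rates known so far come from analytic number theory. Through Watson's formula, the generalized Lindel\"of hypothesis gives the optimal rate, and suitable subconvex bounds would give a power saving \cite{Wa02,BHMWW24}. Unconditional rates are known for Eisenstein series and on average over cusp forms \cite{LS95}, for certain dihedral forms \cite{Sa01}, and for holomorphic forms \cite{HS10,LMR18}. The holomorphic case uses Deligne's bound, whose analogue for Maass forms is open. Soundararajan and Thorner \cite{ST19} proved weak subconvexity without that bound, but this yields decay for a form $\phi$ only when $L(1,\operatorname{ad}\phi)$ is not too small. On the dynamical side, the related rigidity theorem for $\times a$ and $\times b$ has been made quantitative \cite{BLMV09}, but we know of no such version of Lindenstrauss's theorem. To our knowledge, no effective bound valid for all Hecke--Maass forms has been proved on any surface.

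Our approach comes from computable thermodynamic formalism. Binder, He, Li, and Shi \cite{BHLS25} compute equilibrium states without ever evaluating an entropy. They describe the desired measure by countably many one-sided inequalities. These are either global (tangency to a convex function that can be estimated from above) or local (lower bounds on a Jacobian, together with bounds that keep mass away from singular points). The inequalities cut out an effectively compact set of measures, and a uniqueness theorem, used as a black box, then becomes an algorithm. This last step goes back to Galatolo, Hoyrup, and Rojas \cite{GHR11}, and is related to the moduli of uniqueness of proof mining \cite{Ko08}.

We show that the same scheme applies with Lindenstrauss's classification as the black box. His hypotheses, recurrence and positive entropy of ergodic components, cannot be tested by a finite computation. However, they follow from linear inequalities that can be listed by a program and that hold for every Hecke eigenfunction.

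\subsection{Main results}

Throughout, $\cO$ is either $M_2(\Z)$ or an Eichler order in an indefinite quaternion division algebra over $\Q$, embedded in $M_2(\R)$. It is given to an algorithm by a $\Z$-basis with real algebraic entries and by its reduced discriminant $D$. We put
\[
G\coloneqq\SL_2(\R),\qquad \Gamma\coloneqq\cO\cap G,\qquad X\coloneqq\Gamma\backslash G,\qquad Y\coloneqq\Gamma\backslash\HH .
\]
In the \emph{modular case} $\cO=M_2(\Z)$, we let $\oX$ be the one-point compactification of $X$. Otherwise $X$ is compact and $\oX\coloneqq X$.

Let $m$ be the Haar probability measure on $X$, and let $\tau_t$ be the geodesic flow, extended to $\oX$ by fixing $\infty$. For a probability measure $\mu$ and $L>0$, put
\[
\mu^L\coloneqq\frac1L\int_0^L(\tau_t)_*\mu\,dt,\qquad
\disc(\mu)\coloneqq\sup_f\,\bigl|\pair{\mu}{f}-\pair{m}{f}\bigr|,
\]
where $f$ ranges over the $1$-Lipschitz functions from $X$ to $[-1,1]$ (the metric is fixed in Section~\ref{sec:notation}).

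Our first result converts uniqueness into a computable rate. Explicit functions are, roughly, computable functions that are constant near the cusp; see Definition~\ref{def:explicit}.

\begin{theorem}\label{thm:A}
Let $\{u_j\}_{j\in\N}$ be a uniformly explicit sequence of functions on $X$, and put
\begin{equation}\label{eq:K}
\cK\coloneqq\{\mu\in\cP(\oX):\pair{\mu}{u_j\circ\tau_t}\le0\text{ for all }j\in\N\text{ and }t\in\R\}.
\end{equation}
Assume that $m\in\cK$ and that $\cK$ contains no other flow-invariant measure. Then from $\cO$, a program for $\{u_j\}$, and $\eps\in\Q^+$, one can compute $L_0\in\N$ such that $\disc(\mu^L)\le\eps$ for all $\mu\in\cK$ and $L\ge L_0$.
\end{theorem}

A \emph{Hecke eigenfunction} is a function $\Phi\in L^2(X,m)$ of norm one that is an eigenfunction of the Hecke operators $T_n$ for all $n$ prime to $D$. We write $\mu_\Phi\coloneqq|\Phi|^2m$. In the modular case, $\Phi$ is \emph{cuspidal} if its constant term at the cusp vanishes. In the compact case, this word imposes no condition. Theorem~\ref{thm:A} leads to an ergodic theorem that is uniform over all such functions.

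\begin{theorem}\label{thm:B}
There is an algorithm which, on input $\cO$ and $\eps\in\Q^+$, outputs $L_0\in\N$ such that $\disc(\mu_\Phi^L)\le\eps$ for every cuspidal Hecke eigenfunction $\Phi$ and every $L\ge L_0$.
\end{theorem}

A \emph{Hecke--Maass form} is a Laplace eigenfunction on $Y$ whose pullback to $X$ is a cuspidal Hecke eigenfunction. We also write $m$ for the normalized hyperbolic area on $Y$. The following is our main result.

\begin{theorem}\label{thm:C}
There is an algorithm which, on input $\cO$ and $\eps\in\Q^+$, outputs $\Lambda\in\N$ such that
\begin{equation}\label{eq:que}
\Bigl|\int_Yf\,|\phi|^2\,dm-\int_Yf\,dm\Bigr|\le\eps
\end{equation}
for every Hecke--Maass form $\phi$ on $Y$ with Laplace eigenvalue $\lambda\ge\Lambda$ and every $1$-Lipschitz function $f\colon Y\to[-1,1]$.
\end{theorem}

Equivalently, for $\lambda\ge1$ the left side of \eqref{eq:que} is at most $\omega(\lfloor\lambda\rfloor)$, where $\omega$ is a computable function that decreases to zero. This is not a formal consequence of convergence, since a computable sequence can tend to zero with no computable rate. The theorem reduces any statement about all Hecke--Maass forms that follows from $\eps$-equidistribution to a spectral range that can be computed in advance.

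The result is effective in the usual sense of number theory, but it is not explicit. We have no bound on the running time of the algorithm and no formula for $\omega$. In particular, we do not obtain a power or logarithmic saving.

\subsection{Strategy and organization}

The global step follows the first approach of \cite{BHLS25}. The set $\cK$ in \eqref{eq:K} is the set of tangent functionals at $0$ of a convex function $Q$ on $C(\oX)$. This function plays the role of the topological pressure, and it can be computed from above. Uniqueness forces the values of $Q$ on long time averages to converge to the Haar integral. A search therefore finds finite certificates of equidistribution.

The local step follows their second approach. We use three families of inequalities. The first is a lower bound for the mass of a set after transport by a Hecke correspondence, analogous to a lower bound on a Jacobian, and it gives recurrence. The second limits concentration near pieces of geodesics and gives positive entropy. The third keeps mass away from the singular point $\infty$. Up to form and constants, these estimates are due to \cite{Li06}, \cite{BL03,SV19,BrL14}, and \cite{So10}, respectively. We derive them again because the algorithm must know every constant.

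Sections~\ref{sec:notation} and~\ref{sec:prelim} contain notation and the results that we quote. Theorem~\ref{thm:A} is proved in Section~\ref{sec:global} and Theorem~\ref{thm:B} in Section~\ref{sec:local}. In Section~\ref{sec:maass} we lift Hecke--Maass forms to $X$ with an explicit error and deduce Theorem~\ref{thm:C}.

\section{Notation}\label{sec:notation}

We write $\N=\{1,2,\dots\}$ and $x^+=\max\{x,0\}$. The number of divisors of $n$ is $d(n)$, and their sum is $\sigma(n)$. The primes not dividing $D$ are $p_1<p_2<\cdots$, and $p\coloneqq p_1$.

Let $K\coloneqq\mathrm{SO}(2)$ and $a_t\coloneqq\operatorname{diag}(e^{t/2},e^{-t/2})$, so that $\tau_t(x)=xa_t$. We use the Frobenius norm on matrices. It satisfies $\|g\|^2=2\cosh\dist_\HH(g\cdot i,i)$ on $G$. Put $G_R\coloneqq\{g\in G:\|g\|\le R\}$. The metric on $X$ is
\[
\dist(\Gamma g,\Gamma h)\coloneqq\min_{\gamma\in\Gamma}\ \max_{z\in\{i,2i\}}\dist_\HH(\gamma g\cdot z,h\cdot z).
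\]
The projection $X\to Y$, $\Gamma g\mapsto\Gamma g\cdot i$, is then $1$-Lipschitz. We fix an effective enumeration $\{g_i\}_{i\in\N}$ of $\SL_2(\Q)$ and put $x_i\coloneqq\Gamma g_i$.

The set of Borel probability measures on $\oX$, with the weak$^*$ topology, is $\cP(\oX)$. We write $\pair{\mu}{f}=\int f\,d\mu$, and $(\cdot,\cdot)$ for the inner product of $L^2(X,m)$. The cone of nonnegative, compactly supported continuous functions on $X$ is $C_c^+(X)$. We put $A_Lf\coloneqq\frac1L\int_0^Lf\circ\tau_t\,dt$, so that $\pair{\mu}{A_Lf}=\pair{\mu^L}{f}$.

For $n$ prime to $D$, let $\cO_n\coloneqq\{\gamma\in\cO:\det\gamma=n\}$. This set consists of $\sigma(n)$ cosets $\Gamma\gamma$, and it is stable under $\gamma\mapsto\bar\gamma\coloneqq n\gamma^{-1}$. The Hecke operator is
\[
T_nf(\Gamma g)\coloneqq n^{-1/2}\sum_{\gamma\in\Gamma\backslash\cO_n}f\bigl(\Gamma\,n^{-1/2}\gamma g\bigr).
\]
In the modular case we put $\hgt(\Gamma g)\coloneqq\max_{\gamma\in\Gamma}\operatorname{Im}(\gamma g\cdot i)$, and $\theta_\ell\coloneqq\min\{1,(\hgt-\ell)^+\}$ for $\ell\in\N$.

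\section{Preliminaries}\label{sec:prelim}

\subsection{Computable analysis}

A function on $G$ is \emph{computable} if some program, given arbitrarily good approximations to the entries of $g$, returns arbitrarily good approximations to the value at $g$. Computable functions are continuous. They are closed under arithmetic operations, composition, and integration in a parameter. The maximum of a computable function over a box with computable endpoints is a computable number. See \cite{We00} for these facts.

\begin{definition}[Explicit function]\label{def:explicit}
A function $f\colon X\to\R$ is \emph{explicit} if $g\mapsto f(\Gamma g)$ is computable and is constant outside $\Gamma G_R$ for some integer $R\ge2$. A \emph{description} of $f$ is a program for this function together with such an $R$. A sequence of functions is \emph{uniformly explicit} if one algorithm produces descriptions of all its terms.
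\end{definition}

An explicit function extends continuously to $\oX$.

\begin{lemma}\label{lem:explicit}
The following hold, uniformly in $\cO$ and in all the data.
\begin{enumerate}
\item If $f$ and $h$ are explicit and $c$ is a computable number, then $f+h$, $cf$, $fh$, $\max\{f,h\}$, and $f/\max\{1,h\}$ are explicit. So are $f\circ\tau_t$ for $t\in\Q$, $A_Lf$ for $L\in\N$, and $T_nf$.
\item If $f$ is explicit, then $\max_{\oX}f$ is a computable number.
\item The functions $(1-\dist(\cdot,x_i)/\delta)^+$ with $\delta\in\Q^+$ are explicit, and so are the functions $\theta_\ell$ in the modular case. There is a uniformly explicit sequence $\mathcal D$ in $C_c^+(X)$ that is dense in $C_c^+(X)$ for the uniform norm.
\end{enumerate}
\end{lemma}

\begin{proof}
The order $\cO$ is a lattice in $M_2(\R)$ with a known basis. So we can list a finite subset of $\cO$ containing all elements of norm below a given bound, and we can find their determinants exactly. Two elements $\gamma,\gamma'\in\cO_n$ lie in the same coset if and only if $\gamma'\bar\gamma\in n\cO$. Hence a search finds coset representatives $\gamma_1,\dots,\gamma_{\sigma(n)}$.

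(i) All the listed functions are computable, so it remains to give radii. For the pointwise operations, take the larger of the given radii. For $f\circ\tau_t$ and $A_Lf$, round up $e^{|t|/2}R$ and $e^{L/2}R$. For $T_nf$, round up $R'\coloneqq R\max_j\|n^{-1/2}\gamma_j\|$. Indeed, if $n^{-1/2}\gamma g\in\Gamma G_R$ for some $\gamma\in\cO_n$, then $g\in n^{-1/2}\bar\gamma\,\Gamma G_R\subseteq\Gamma G_{R'}$.

(ii) Suppose that $\Gamma G_R\neq G$. As $G$ is connected, the closed set $\Gamma G_R$ has a boundary point, which we may take in $G_R$. Thus $G_{R+1}$ contains points outside $\Gamma G_R$. In either case, the maximum of $f$ on $\oX$ equals the maximum of $g\mapsto f(\Gamma g)$ on $G_{R+1}$. The Cartan decomposition parametrizes $G_{R+1}$ computably by a box.

(iii) By the formula for $\|g\|$, only a computable finite set of $\gamma$ matters in the definitions of $\dist$ and $\hgt$. By the same formula, a ball about $x_i$ lies in $\Gamma G_R$ for a computable $R$, and so does the set $\{\hgt\le\ell+1\}$. For $\mathcal D$, take all finite maxima of functions $c\,(1-\dist(\cdot,x_i)/\delta)^+$ with $c,\delta\in\Q^+$. Density follows from uniform continuity.
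\end{proof}

\subsection{Hecke operators and measure rigidity}

We recall some standard facts; see \cite[Section~1]{IS95} and \cite[Section~8]{Li06}. The operators $T_n$ are bounded and self-adjoint on $L^2(X,m)$, commute with right translations, and satisfy
\begin{equation}\label{eq:hecke}
T_nT_{n'}=\sum_{k\mid(n,n')}T_{nn'/k^2}.
\end{equation}
The eigenvalues $\lambda_n$ of a Hecke eigenfunction are therefore real and satisfy the same relations.

Join $\Gamma g$ to the $p+1$ points $\Gamma p^{-1/2}\gamma g$ with $\gamma\in\Gamma\backslash\cO_p$. This partitions $X$ into $(p+1)$-regular trees. Let $S_kf(x)$ be the sum of $f$ over the $(p+1)p^{k-1}$ points at distance $k\ge1$ from $x$ in its tree. Then
\begin{equation}\label{eq:spheres}
S_1=p^{1/2}T_p,\qquad S_1^2=S_2+(p+1)T_1,\qquad S_1S_k=S_{k+1}+pS_{k-1}\quad(k\ge2).
\end{equation}
In particular, each $S_k$ is self-adjoint and preserves explicit functions.

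We use two deep results. The first is the measure classification.

\begin{theorem}[Lindenstrauss {\cite[Theorem~1.1]{Li06}}]\label{thm:lind}
Let $\mu$ be a flow-invariant Borel probability measure on $X$ such that
\begin{enumerate}
\item almost every ergodic component of $\mu$ has positive entropy, and
\item for every Borel set $E$ and $\mu$-a.e.\ $x\in E$, we have $S_{2j}\one_E(x)>0$ for infinitely many $j$.
\end{enumerate}
Then $\mu=m$.
\end{theorem}

This is the case of the cited theorem with the group $G\times\SL_2(\Q_p)$, the compact subgroup $\SL_2(\Z_p)$, and the lattice of norm one elements of $\cO[1/p]$. By strong approximation, the double quotient is $X$. The $\SL_2(\Q_p)$-leaf of a point consists of the vertices at even distance from it, so (ii) is Lindenstrauss's recurrence hypothesis. His conclusion implies that $\mu$ is $G$-invariant.

\begin{theorem}[Soundararajan {\cite[Theorem~3]{So10}}]\label{thm:sound}
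Suppose that $\lambda_1=1$ and $\lambda_n\lambda_{n'}=\sum_{k\mid(n,n')}\lambda_{nn'/k^2}$ for all $n,n'\in\N$. Then for $1\le\ell\le t$,
\[
\sum_{n\le t/\ell}|\lambda_n|^2\le10^8\,\frac{1+\log\ell}{\sqrt\ell}\sum_{n\le t}|\lambda_n|^2 .
\]
\end{theorem}

\section{Step I: Global argument via convex analysis}\label{sec:global}

In this section we work under the hypotheses of Theorem~\ref{thm:A}. The set $\cK$ is convex, compact, and invariant under the flow. By continuity, it is enough to impose the inequalities in \eqref{eq:K} for $t\in\Q$.

Let $\mathcal C$ be the set of finite linear combinations, with nonnegative coefficients, of the functions $u_j\circ\tau_t$ with $j\in\N$ and $t\in\Q$. Define
\begin{equation}\label{eq:Q}
Q(f)\coloneqq\inf_{u\in\mathcal C}\ \max_{\oX}\,(f-u)\qquad\text{for }f\in C(\oX).
\end{equation}

\begin{prop}\label{prop:dual}
We have $Q(f)=\max_{\mu\in\cK}\pair{\mu}{f}$ for each $f\in C(\oX)$. If $f$ is explicit, then from its description one can compute a sequence of rational upper bounds converging to $Q(f)$.
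\end{prop}

\begin{proof}
For $\mu\in\cK$ and $u\in\mathcal C$, we have $\pair{\mu}{f}\le\pair{\mu}{f-u}\le\max(f-u)$. Hence $\pair{\mu}{f}\le Q(f)$. In particular $Q$ is finite, since $m\in\cK$. As $\mathcal C$ is a convex cone, $Q$ is sublinear.

By the Hahn--Banach theorem, there is a linear functional $F\le Q$ with $F(f)=Q(f)$. Since $F(h)\le\max h$ for every $h$, this functional is a probability measure. It lies in $\cK$, because $F(u)\le Q(u)\le0$ for $u\in\mathcal C$. This proves the formula.

The infimum in \eqref{eq:Q} does not change if we allow only rational coefficients. These combinations can be enumerated, and for each of them $\max(f-u)$ is computable by Lemma~\ref{lem:explicit}. This proves the second statement.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:A}]
We first record the only consequence of uniqueness that we need.

\smallskip
\emph{Claim~1.} For each $f\in C(\oX)$, we have $Q(A_Lf)\to\pair{m}{f}$ as $L\to\infty$. Moreover, every $\mu\in\cK$ satisfies $\mu(X)=1$.

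\smallskip
\emph{Proof of Claim~1.} Choose any measures $\mu_L\in\cK$. The averages $\mu_L^L$ lie in $\cK$, and each of their limit points as $L\to\infty$ is flow-invariant. Hence $\mu_L^L\to m$. By Proposition~\ref{prop:dual}, we may choose $\mu_L$ with $Q(A_Lf)=\pair{\mu_L^L}{f}$, which gives the first statement. For the second, take $\mu_L=\mu$. Averaging preserves the mass of the closed set $\oX\smallsetminus X$, and this mass cannot decrease in a limit. This proves Claim~1.

\smallskip
Put $\delta\coloneqq\eps/7$ and $b_i\coloneqq2(1-\dist(\cdot,x_i)/\delta)^+$. For $M\in\N$, define explicit functions
\[
\psi_i\coloneqq\frac{b_i}{\max\{1,b_1+\dots+b_M\}}\quad(1\le i\le M),\qquad\psi_0\coloneqq1-\sum_{i=1}^M\psi_i .
\]
They are nonnegative, and $\psi_0$ vanishes within distance $\delta/2$ of $x_1,\dots,x_M$. The algorithm runs through all pairs $(M,L_1)\in\N^2$ in parallel, computing the upper bounds of Proposition~\ref{prop:dual}. It stops when it has verified, for some pair, that
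\begin{equation}\label{eq:cert}
Q(A_{L_1}\psi_0)<\delta\qquad\text{and}\qquad\sum_{i=1}^M\bigl(Q(A_{L_1}\psi_i)+Q(-A_{L_1}\psi_i)\bigr)<\delta .
\end{equation}
It then outputs $L_0\coloneqq\lceil L_1/\delta\rceil$.

\smallskip
\emph{Claim~2.} The algorithm halts.

\smallskip
\emph{Proof of Claim~2.} The points $x_i$ are dense in $X$, so $\pair{m}{\psi_0}<\delta$ for some $M$. For this $M$, Claim~1 shows that the left sides in \eqref{eq:cert} tend to $\pair{m}{\psi_0}$ and to $0$ as $L_1\to\infty$. So both strict inequalities hold for large $L_1$, and the upper bounds eventually detect this. This proves Claim~2.

\smallskip
It remains to check the output. Let $\mu\in\cK$ and $\nu\coloneqq\mu^{L_1}$. Since $m=m^{L_1}$ and $m\in\cK$, both $\pair{\nu}{\psi_i}$ and $\pair{m}{\psi_i}$ lie between $-Q(-A_{L_1}\psi_i)$ and $Q(A_{L_1}\psi_i)$. If $f\colon X\to[-1,1]$ is $1$-Lipschitz, then $|f-\sum_{i\ge1}f(x_i)\psi_i|\le\delta+\psi_0$. Hence, by \eqref{eq:cert},
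\[
|\pair{\nu}{f}-\pair{m}{f}|\le\sum_{i=1}^M|\pair{\nu}{\psi_i}-\pair{m}{\psi_i}|+2\delta+\pair{\nu}{\psi_0}+\pair{m}{\psi_0}\le5\delta .
\]
The same bound holds with $(\tau_t)_*\mu\in\cK$ in place of $\mu$. For $L\ge L_0$, cut $[0,L]$ into intervals of length $L_1$ and a shorter remainder. This gives $\disc(\mu^L)\le5\delta+2L_1/L\le\eps$.
\end{proof}

\begin{remark}
When the algorithm halts, it has found finitely many pointwise inequalities between explicit functions, and these prove that its output is correct. Uniqueness only guarantees that such a certificate exists.
\end{remark}

\section{Step II: Local inequalities via Hecke correspondences}\label{sec:local}

We now construct the sequence $\{u_j\}$. Subsection~\ref{sub:ineq} proves three families of inequalities for Hecke eigenfunctions. Subsection~\ref{sub:rigid} shows that, for an arbitrary invariant measure, they imply the hypotheses of Theorem~\ref{thm:lind}.

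\subsection{Three families of inequalities}\label{sub:ineq}

For $N\in\N$, let $\mathcal N_N$ be the set of all divisors of the numbers $p_i^2p_j^2$ with $1\le i,j\le N$. For $f\in C_c^+(X)$, put
\[
\beta_N(f)\coloneqq\max_{n\in\mathcal N_N}\sqrt n\,\|f\cdot T_nf\|_\infty .
\]
Consider the following conditions on a measure $\mu\in\cP(\oX)$:
\begin{align}
\pair{\mu}{f}&\le6\,\pair{\mu}{(S_{k-1}+S_k+S_{k+1})f}&&\text{for }f\in C_c^+(X),\ k\ge2,\tag{R}\label{R}\\
\pair{\mu}{f^2}&\le24\,\beta_N(f)/N&&\text{for }f\in C_c^+(X),\ N\in\N,\tag{E}\label{E}\\
\pair{\mu}{\theta_\ell}&\le10^8(1+\log\ell)/\sqrt\ell&&\text{for }\ell\in\N.\tag{T}\label{T}
\end{align}
Condition \eqref{T} is imposed only in the modular case.

\begin{prop}\label{prop:ineq}
If $\Phi$ is a cuspidal Hecke eigenfunction, then $\mu_\Phi$ satisfies \eqref{R}, \eqref{E}, and \eqref{T}. So does $m$.
\end{prop}

\begin{proof}
Write $T_n\Phi=\lambda_n\Phi$. Cuspidality is used only for \eqref{T}. Since the constant $1$ is a Hecke eigenfunction, and $m(\hgt>\ell)=3/(\pi\ell)$ in the modular case, the statement about $m$ will follow as well.

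\smallskip
\emph{Proof of \eqref{R}.} By \eqref{eq:spheres}, we have $S_k\Phi=p^{k/2}s_k\Phi$ for $k\ge1$, where
\[
s_0\coloneqq1+1/p,\qquad s_1\coloneqq\lambda_p,\qquad s_{k+1}\coloneqq\lambda_ps_k-s_{k-1}.
\]
The Cauchy--Schwarz inequality on the sphere of radius $k$ gives, almost everywhere,
\[
S_k(|\Phi|^2)\ge\frac{|S_k\Phi|^2}{(p+1)p^{k-1}}\ge\frac23\,s_k^2\,|\Phi|^2 .
\]
If $|\lambda_p|>2$, then $|s_k|$ is nondecreasing by induction, so $|s_k|\ge1$. If $|\lambda_p|\le2$, we use that $s_k^2-s_{k-1}s_{k+1}$ does not depend on $k$. Its value is $(1+1/p)^2-\lambda_p^2/p\ge(1-1/p)^2\ge1/4$. In both cases $s_{k-1}^2+s_k^2+s_{k+1}^2\ge1/4$. Therefore
\[
(S_{k-1}+S_k+S_{k+1})(|\Phi|^2)\ge|\Phi|^2/6\qquad\text{for }k\ge2.
\]
Integrating against $f$ and using the symmetry of the $S_k$ gives \eqref{R}.

\smallskip
\emph{Proof of \eqref{E}.} Since $\lambda_{p_j^2}=\lambda_{p_j}^2-1$, we can choose $n_j\in\{p_j,p_j^2\}$ with $|\lambda_{n_j}|\ge1/2$. Let $A\coloneqq\sum_{j\le N}\operatorname{sgn}(\lambda_{n_j})T_{n_j}$. Its eigenvalue on $\Phi$ is at least $N/2$. Viewing $f$ as a multiplication operator, we get
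\begin{equation}\label{eq:amp}
\tfrac14N^2\pair{\mu_\Phi}{f^2}\le\|fA\Phi\|_2^2\le\|fA\|_{\rm op}^2=\|fA^2f\|_{\rm op}.
\end{equation}
For $\Psi\in L^2(X,m)$, the inequality $2|\Psi(x)\Psi(y)|\le|\Psi(x)|^2+|\Psi(y)|^2$ and the symmetry of $T_n$ give
\[
|(fT_n(f\Psi),\Psi)|\le\int f\cdot T_nf\cdot|\Psi|^2\,dm .
\]
As $fT_nf$ is self-adjoint, its operator norm is at most $n^{-1/2}\beta_N(f)$ for $n\in\mathcal N_N$.

By \eqref{eq:hecke}, $T_{n_i}T_{n_j}=T_{n_in_j}$ for $i\ne j$, while $T_{n_j}^2$ equals $T_1+T_{p_j^2}$ or $T_1+T_{p_j^2}+T_{p_j^4}$. Since $n_j\ge j$,
\[
\|fA^2f\|_{\rm op}\le\beta_N(f)\biggl(\Bigl(\sum_{j\le N}j^{-1/2}\Bigr)^2+\sum_{j\le N}\bigl(1+p_j^{-1}+p_j^{-2}\bigr)\biggr)\le6N\beta_N(f).
\]
Together with \eqref{eq:amp}, this gives \eqref{E}.

\smallskip
\emph{Proof of \eqref{T}.} Use Iwasawa coordinates $(v,y,k)$ with $g\cdot i=v+iy$ and $k\in K$, and expand
\[
\Phi(v,y,k)=\sum_{j\ne0}F_j(y,k)e^{2\pi ijv}.
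\]
Compute $T_n\Phi$ with the usual upper triangular coset representatives and compare the coefficients of $e^{\pm2\pi iv}$. This gives $F_{\pm n}(y,k)=\lambda_nn^{-1/2}F_{\pm1}(ny,k)$. Put $w(t)\coloneqq\int_K(|F_1(t,k)|^2+|F_{-1}(t,k)|^2)\,dk$. For $\ell\ge1$, the region $y>\ell$ modulo integer translations and $\pm1$ embeds in $X$. So Parseval's identity gives
\[
\mu_\Phi(\hgt>\ell)=c\sum_{n\ge1}\frac{\lambda_n^2}{n}\int_\ell^\infty w(ny)\,\frac{dy}{y^2}=c\int_\ell^\infty w(t)\sum_{n\le t/\ell}\lambda_n^2\,\frac{dt}{t^2},
\]
where $c$ is a normalizing constant. By Theorem~\ref{thm:sound}, this is at most $10^8(1+\log\ell)\ell^{-1/2}\mu_\Phi(\hgt>1)$. Since $\theta_\ell\le\one_{\{\hgt>\ell\}}$, we obtain \eqref{T}.
\end{proof}

\subsection{Recurrence and entropy}\label{sub:rigid}

In this subsection, $\mu$ is a Borel probability measure on $X$ that need not come from an eigenfunction. The first lemma is the argument of \cite[Section~8]{Li06}.

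\begin{lemma}\label{lem:rec}
If $\mu$ satisfies \eqref{R}, then it satisfies hypothesis~{\rm(ii)} of Theorem~\ref{thm:lind}.
\end{lemma}

\begin{proof}
For each $k$, condition \eqref{R} is an inequality between two finite Borel measures. So it also holds for indicator functions of Borel sets. Given $E$ and $\ell\in\N$, put
\[
E_\ell\coloneqq\{x\in E:S_{2j}\one_E(x)=0\text{ for all }j\ge\ell\}.
\]
Two points of $E_\ell$ at even distance in the same tree are at distance less than $2\ell$. Hence each tree contains at most $2b$ points of $E_\ell$, where $b$ is the size of a ball of radius $2\ell$. Thus $\sum_{k\ge1}S_k\one_{E_\ell}\le2b$ everywhere. Summing \eqref{R} over $k=2,5,\dots,3J-1$ gives $J\mu(E_\ell)\le12b$ for every $J$. So every $E_\ell$ is null.
\end{proof}

For $0<\eta\le1$, define the open tube
\[
B_\eta\coloneqq\{b\in G:|b_{11}|,|b_{22}|<2\text{ and }|b_{12}|,|b_{21}|<\eta\}.
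\]
It is closed under inversion. The next lemma uses the observation of Bourgain and Lindenstrauss \cite{BL03} that Hecke returns to a thin tube commute. Its constants are not needed by the algorithm.

\begin{lemma}\label{lem:tube}
Suppose that $\mu$ satisfies \eqref{E}. For each compact set $\Omega\subseteq X$, there is $C$ such that $\mu(xB_\eta)\le C\eta^{1/8}$ for all $x\in\Omega$ and $0<\eta\le1$.
\end{lemma}

\begin{proof}
Write $x=\Gamma g$ with $g$ in a fixed compact subset of $G$. Since $\cO$ is a lattice in $M_2(\R)$, there is $c\in(0,1]$, depending only on that subset, such that every nonzero element of $g^{-1}\cO g$ has an entry of modulus at least $c$.

\smallskip
\emph{Claim.} If $80n\eta<c$, then the set $\mathcal R_n\coloneqq\{\gamma\in\cO_n:n^{-1/2}g^{-1}\gamma g\in B_\eta B_\eta\}$ has at most $40\,d(n)$ elements.

\smallskip
\emph{Proof of the claim.} Matrices in $B_\eta B_\eta$ have diagonal entries of modulus less than $5$ and off-diagonal entries of modulus less than $4\eta$. For $\gamma,\gamma'\in\mathcal R_n$, the entries of $g^{-1}(\gamma\gamma'-\gamma'\gamma)g$ therefore have modulus at most $80n\eta<c$. So $\gamma$ and $\gamma'$ commute.

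There are at most two scalars in $\mathcal R_n$, so we may assume that it contains a nonscalar element $\gamma_0$. Then $\mathcal R_n\subseteq F\coloneqq\Q[\gamma_0]$. The matrix $g^{-1}(\gamma_0-\bar\gamma_0)g$ is nonzero and traceless, and its off-diagonal entries have modulus less than $8\sqrt n\,\eta<c/10$. Its diagonal entries thus have modulus at least $c$, and its determinant is negative. Hence $F$ is a real quadratic field or is isomorphic to $\Q\times\Q$.

The elements of $\mathcal R_n$ are integral elements of $F$ of norm $n$. Their eigenvalues have modulus at most $9\sqrt n$, and hence at least $\sqrt n/9$. If $F\cong\Q\times\Q$, there are at most $2d(n)$ such elements. If $F$ is a field, it has at most $d(n)$ ideals of norm $n$. Two elements of $\mathcal R_n$ that generate the same ideal differ by a unit of modulus between $1/81$ and $81$. A fundamental unit is at least $(1+\sqrt5)/2$, so there are fewer than $40$ such units. This proves the claim.

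\smallskip
Let $f\in C_c^+(X)$ be at most $1$ and supported in $xB_\eta$. Take $y=\Gamma gb$ with $b\in B_\eta$. Each coset that contributes to $T_nf(y)$ has a representative $\gamma$ with $n^{-1/2}\gamma gb\in gB_\eta$, so that $\gamma\in\mathcal R_n$. Hence $\sqrt n\,T_nf(y)\le\#\mathcal R_n$.

Every $n\in\mathcal N_N$ satisfies $n\le p_N^4$ and $d(n)\le9$. So $\beta_N(f)\le360$ whenever $80p_N^4\eta<c$. Taking the supremum over $f$ in \eqref{E} gives $\mu(xB_\eta)\le8640/N$ for such $N$. By Chebyshev's bound, $p_N=O(N^2)$. So for small $\eta$ we may take $N$ of order $\eta^{-1/8}$. The remaining values of $\eta$ are covered by enlarging $C$.
\end{proof}

The passage from tubes to entropy is standard (cf.\ \cite{BL03,ELMV12}). We include a proof that allows for the cusp.

\begin{lemma}\label{lem:ent}
If $\mu$ is flow-invariant and satisfies \eqref{E}, then almost every ergodic component of $\mu$ has positive entropy.
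\end{lemma}

\begin{proof}
Let $U_\rho$ be the set of $g\in G$ such that all entries of $g-1$ have modulus less than $\rho$. For $\rho\le1/10$, we have $U_\rho^{-1}=U_\rho$, $U_\rho U_\rho\subseteq U_{3\rho}$, and $a_{\mp1}U_\rho a_{\pm1}\subseteq U_{3\rho}$. Moreover, $U_{3\rho}$ can be split into at most $C_0$ pieces $Z$ with $Z^{-1}Z\subseteq U_\rho$, where $C_0$ is an absolute constant.

Suppose that the lemma fails. Then $\mu\ge w\nu$ for some $w>0$ and some flow-invariant probability measure $\nu$ with $h_\nu(\tau_1)=0$. Fix $\alpha>0$ with $\alpha(1+12\log C_0)<1/8$, and a compact set $\Omega$ with $\nu(\Omega)>1-\alpha$. Choose $\rho\le1/10$ such that $g\mapsto xg$ is injective on $U_{3\rho}$ for each $x\in\Omega$. Let $\xi$ be a finite Borel partition consisting of $X\smallsetminus\Omega$ and of sets $P\subseteq\Omega$ with $P\subseteq xU_\rho$ for all $x\in P$. Put $\xi_n\coloneqq\bigvee_{|j|\le n}\tau_{-j}\xi$. An integer $j\in[-n,n]$ is \emph{bad} for an atom $P$ of $\xi_n$ if $\tau_jP\subseteq X\smallsetminus\Omega$.

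\smallskip
\emph{Claim.} If $P\in\xi_n$ has $b$ bad times and $0$ is not bad, then $P$ is covered by at most $C_0^b$ sets $xB_{e^{-n}}$ with $x\in\Omega$.

\smallskip
\emph{Proof of the claim.} For $x,y\in P$, let $g(x,y)$ be the unique element of $U_\rho$ with $y=xg(x,y)$. Put $g_j(x,y)\coloneqq a_{-j}g(x,y)a_j$, so that $\tau_jy=(\tau_jx)g_j(x,y)$. By injectivity, $g_j(y,y')=g_j(x,y)^{-1}g_j(x,y')$. Call $P'\subseteq P$ \emph{tight} on an interval $I\ni0$ of integers if $g_j(x,y)\in U_\rho$ for all $x,y\in P'$ and $j\in I$. The set $P$ is tight on $\{0\}$.

Let $P'$ be tight on $I$, and let $j\in[-n,n]$ be adjacent to $I$. Then $g_j(x,y)\in U_{3\rho}$ on $P'$. If $j$ is not bad, then $\tau_jy\in(\tau_jx)U_\rho$. Injectivity at $\tau_jx$ gives $g_j(x,y)\in U_\rho$, so $P'$ is tight on $I\cup\{j\}$. If $j$ is bad, fix $x\in P'$ and split $P'$ according to the piece of $U_{3\rho}$ that contains $g_j(x,y)$. This gives at most $C_0$ sets that are tight on $I\cup\{j\}$.

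By induction, $P$ is a union of at most $C_0^b$ sets that are tight on $[-n,n]$. On such a set, the off-diagonal entries of $g(x,y)$ have modulus less than $e^{-n}$. This proves the claim.

\smallskip
Since $H_\nu(\xi_n)=o(n)$, Markov's inequality shows that for large $n$ the atoms of measure at least $e^{-\alpha n}$ have total $\nu$-measure at least $3/4$. There are at most $e^{\alpha n}$ of them. The expected number of bad times is at most $3\alpha n$, so the atoms with at most $12\alpha n$ bad times have total measure at least $3/4$. So do the atoms for which $0$ is not bad. Applying the claim and Lemma~\ref{lem:tube} to the atoms with all three properties, we get
\[
\tfrac14\le e^{\alpha n}\,C_0^{12\alpha n}\,w^{-1}Ce^{-n/8}.
\]
By the choice of $\alpha$, this is false for large $n$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}

\begin{proof}[\bf Proof of Theorem~\ref{thm:B}]
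Let $\{u_j\}_{j\in\N}$ enumerate the functions
\[
f-6(S_{k-1}+S_k+S_{k+1})f,\qquad f^2-24\beta_N(f)/N,\qquad\theta_\ell-10^8(1+\log\ell)/\sqrt\ell,
\]
where $f\in\mathcal D$, $k\ge2$, and $N,\ell\in\N$. The third family is omitted in the compact case. By Lemma~\ref{lem:explicit}, this sequence is uniformly explicit, and a program for it can be computed from $\cO$. Define $\cK$ by \eqref{eq:K}.

Right translates of cuspidal Hecke eigenfunctions are cuspidal Hecke eigenfunctions. So by Proposition~\ref{prop:ineq}, $\cK$ contains $m$ and all the measures $\mu_\Phi$ in the statement.

Let $\mu\in\cK$ be flow-invariant. Both sides of \eqref{R} and \eqref{E} are continuous in $f$ for the uniform norm, so $\mu$ satisfies these conditions for all $f\in C_c^+(X)$. In the modular case $\theta_\ell(\infty)=1$, so letting $\ell\to\infty$ in \eqref{T} gives $\mu(\{\infty\})=0$. Thus $\mu$ is a probability measure on $X$. By Lemmas~\ref{lem:rec} and~\ref{lem:ent} and Theorem~\ref{thm:lind}, we get $\mu=m$. Theorem~\ref{thm:A} now gives the result.
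\end{proof}

\section{A computable rate for Hecke--Maass forms}\label{sec:maass}

To pass from $X$ to $Y$, we use the positive microlocal lift of Wolpert and Lindenstrauss \cite{Wo01,Li01}, which builds on \cite{Ze87}. We do not need its approximate invariance. We show instead that its projection to $Y$ barely changes along the flow for a long time.

\subsection{The lift}

Consider the elements
\[
\sH=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad\sV=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad\sW=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad\sE^\pm=\tfrac12(\sH\pm i\sV)
\]
of the complexified Lie algebra, acting on functions on $X$ by right differentiation. The adjoint of $\sE^+$ is $-\sE^-$. For a real Lipschitz function $f$ on $Y$, we have $|\sE^+f|=|\nabla f|$ almost everywhere.

Let $\phi$ be a Hecke--Maass form with eigenvalue $\frac14+r^2$, where $r\ge1$, and put $s\coloneqq\frac12+ir$. It generates a principal series representation in $L^2(X,m)$. This representation has an orthonormal basis $\{\phi_n\}_{n\in\Z}$ with $\phi_0=\phi$ and
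\begin{equation}\label{eq:ladder}
\sW\phi_n=2in\,\phi_n,\qquad\sE^\pm\phi_n=(s\pm n)\,\phi_{n\pm1};
\end{equation}
see \cite{Li01}. The $\phi_n$ are smooth cuspidal Hecke eigenfunctions with the same Hecke eigenvalues as $\phi$. In the modular case they decay rapidly at the cusp. Put
\[
N\coloneqq\lfloor r^{2/3}\rfloor,\qquad\Phi\coloneqq(2N+1)^{-1/2}\sum_{|n|\le N}\phi_n .
\]
Then $\Phi$ is a cuspidal Hecke eigenfunction.

\begin{lemma}\label{lem:lift}
For each $1$-Lipschitz function $f\colon Y\to[-1,1]$ and each $t\in\R$,
\[
\Bigl|\pair{\mu_\Phi}{f\circ\tau_t}-\int_Yf\,|\phi|^2\,dm\Bigr|\le4e^{|t|}r^{-1/3}.
\]
\end{lemma}

\begin{proof}
Put $I_n\coloneqq\int f|\phi_n|^2\,dm$. By \eqref{eq:ladder}, integration by parts, and the identity $\bar s-n-1=-(s+n)$,
\begin{align*}
(s+n)I_{n+1}=(f\sE^+\phi_n,\phi_{n+1})&=-((\sE^+f)\phi_n,\phi_{n+1})-(f\phi_n,\sE^-\phi_{n+1})\\
&=-((\sE^+f)\phi_n,\phi_{n+1})+(s+n)I_n .
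\end{align*}
Since $|s+n|\ge r$, we get $|I_{n+1}-I_n|\le1/r$, and so $|I_n-I_0|\le|n|/r$.

Let $\Psi=\sum_nc_n\phi_n$ be a smooth unit vector. Multiplication by the right $K$-invariant function $f$ preserves weights, so $\int f|\Psi|^2\,dm=\sum_n|c_n|^2I_n$. Hence
\begin{equation}\label{eq:weights}
\Bigl|\int f|\Psi|^2\,dm-I_0\Bigr|\le\frac1r\sum_n|n|\,|c_n|^2\le\frac{\|\sW\Psi\|_2}{2r}.
\end{equation}

We have $\|\sW\Phi\|_2\le2N\le2r^{2/3}$. Next, consider $i\sV=\sE^+-\sE^-$ applied to $\sum_{|n|\le N}\phi_n$. By \eqref{eq:ladder}, the coefficient of $\phi_n$ is $2n$ for $|n|<N$. The four other nonzero coefficients are $\pm(s+N-1)$ and $\pm(s+N)$, each of modulus at most $5r/2$. Since $2N+1\ge r^{2/3}$,
\[
\|\sV\Phi\|_2\le2N+\frac{5r}{\sqrt{2N+1}}\le7r^{2/3}.
\]

Now take $\Psi\coloneqq\Phi\circ\tau_{-t}$, so that $\int f|\Psi|^2\,dm=\pair{\mu_\Phi}{f\circ\tau_t}$. Since $a_t\sW a_{-t}=(\cosh t)\sW+(\sinh t)\sV$, we have
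\[
\|\sW\Psi\|_2\le\cosh t\,\|\sW\Phi\|_2+|\sinh t|\,\|\sV\Phi\|_2\le7e^{|t|}r^{2/3}.
\]
The lemma follows from \eqref{eq:weights}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:C}}

\begin{proof}[\bf Proof of Theorem~\ref{thm:C}]
We may assume that $\eps\le1$. Run the algorithm of Theorem~\ref{thm:B} on $\cO$ and $\eps/2$ to obtain $L_0$. Output an integer
\[
\Lambda\ge\tfrac14+\bigl(8e^{L_0}/\eps\bigr)^6 .
\]
Let $\phi$ be a Hecke--Maass form with eigenvalue $\frac14+r^2\ge\Lambda$, and let $\Phi$ be its lift. Let $f\colon Y\to[-1,1]$ be $1$-Lipschitz. Averaging Lemma~\ref{lem:lift} over $t\in[0,L_0]$ gives
\[
\Bigl|\pair{\mu_\Phi^{L_0}}{f}-\int_Yf\,|\phi|^2\,dm\Bigr|\le4e^{L_0}r^{-1/3}\le\frac\eps2 .
\]
The pullback of $f$ to $X$ is $1$-Lipschitz, so Theorem~\ref{thm:B} gives $|\pair{\mu_\Phi^{L_0}}{f}-\pair{m}{f}|\le\eps/2$. These two bounds prove \eqref{eq:que}.
\end{proof}

\begin{thebibliography}{BHMWW24}

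\bibitem[BHLS25]{BHLS25} \textsc{Binder,~I.}, \textsc{He,~Q.}, \textsc{Li,~Z.}, and \textsc{Shi,~X.}, Computable thermodynamic formalism. Preprint, arXiv:2512.01259, 2025.

\bibitem[BHMWW24]{BHMWW24} \textsc{Bisain,~A.}, \textsc{Humphries,~P.}, \textsc{Mandelshtam,~A.}, \textsc{Walsh,~N.}, and \textsc{Wang,~X.}, Subconvexity implies effective quantum unique ergodicity for Hecke--Maa{\ss} cusp forms on $\SL_2(\Z)\backslash\SL_2(\R)$. \textit{Essent.\ Number Theory} \textbf{3} (2024).

\bibitem[BL03]{BL03} \textsc{Bourgain,~J.} and \textsc{Lindenstrauss,~E.}, Entropy of quantum limits. \textit{Comm.\ Math.\ Phys.} \textbf{233} (2003), 153--171.

\bibitem[BLMV09]{BLMV09} \textsc{Bourgain,~J.}, \textsc{Lindenstrauss,~E.}, \textsc{Michel,~P.}, and \textsc{Venkatesh,~A.}, Some effective results for $\times a\times b$. \textit{Ergodic Theory Dynam.\ Systems} \textbf{29} (2009), 1705--1722.

\bibitem[BrL14]{BrL14} \textsc{Brooks,~S.} and \textsc{Lindenstrauss,~E.}, Joint quasimodes, positive entropy, and quantum unique ergodicity. \textit{Invent.\ Math.} \textbf{198} (2014), 219--259.

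\bibitem[CdV85]{CdV85} \textsc{Colin de Verdi\`ere,~Y.}, Ergodicit\'e et fonctions propres du laplacien. \textit{Comm.\ Math.\ Phys.} \textbf{102} (1985), 497--502.

\bibitem[ELMV12]{ELMV12} \textsc{Einsiedler,~M.}, \textsc{Lindenstrauss,~E.}, \textsc{Michel,~P.}, and \textsc{Venkatesh,~A.}, The distribution of closed geodesics on the modular surface, and Duke's theorem. \textit{Enseign.\ Math.} \textbf{58} (2012), 249--313.

\bibitem[GHR11]{GHR11} \textsc{Galatolo,~S.}, \textsc{Hoyrup,~M.}, and \textsc{Rojas,~C.}, Dynamics and abstract computability: computing invariant measures. \textit{Discrete Contin.\ Dyn.\ Syst.} \textbf{29} (2011), 193--212.

\bibitem[HS10]{HS10} \textsc{Holowinsky,~R.} and \textsc{Soundararajan,~K.}, Mass equidistribution for Hecke eigenforms. \textit{Ann.\ of Math.\ (2)} \textbf{172} (2010), 1517--1528.

\bibitem[IS95]{IS95} \textsc{Iwaniec,~H.} and \textsc{Sarnak,~P.}, $L^\infty$ norms of eigenfunctions of arithmetic surfaces. \textit{Ann.\ of Math.\ (2)} \textbf{141} (1995), 301--320.

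\bibitem[Ko08]{Ko08} \textsc{Kohlenbach,~U.}, \textit{Applied Proof Theory: Proof Interpretations and their Use in Mathematics}, Springer, Berlin, 2008.

\bibitem[LMR18]{LMR18} \textsc{Lester,~S.}, \textsc{Matom\"aki,~K.}, and \textsc{Radziwi{\l}{\l},~M.}, Small scale distribution of zeros and mass of modular forms. \textit{J.\ Eur.\ Math.\ Soc.} \textbf{20} (2018), 1595--1627.

\bibitem[Li01]{Li01} \textsc{Lindenstrauss,~E.}, On quantum unique ergodicity for $\Gamma\backslash\HH\times\HH$. \textit{Int.\ Math.\ Res.\ Not.} (2001), 913--933.

\bibitem[Li06]{Li06} \textsc{Lindenstrauss,~E.}, Invariant measures and arithmetic quantum unique ergodicity. \textit{Ann.\ of Math.\ (2)} \textbf{163} (2006), 165--219.

\bibitem[LS95]{LS95} \textsc{Luo,~W.} and \textsc{Sarnak,~P.}, Quantum ergodicity of eigenfunctions on $\mathrm{PSL}_2(\Z)\backslash\HH^2$. \textit{Publ.\ Math.\ Inst.\ Hautes \'Etudes Sci.} \textbf{81} (1995), 207--237.

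\bibitem[RS94]{RS94} \textsc{Rudnick,~Z.} and \textsc{Sarnak,~P.}, The behaviour of eigenstates of arithmetic hyperbolic manifolds. \textit{Comm.\ Math.\ Phys.} \textbf{161} (1994), 195--213.

\bibitem[Sa01]{Sa01} \textsc{Sarnak,~P.}, Estimates for Rankin--Selberg $L$-functions and quantum unique ergodicity. \textit{J.\ Funct.\ Anal.} \textbf{184} (2001), 419--453.

\bibitem[Sa11]{Sa11} \textsc{Sarnak,~P.}, Recent progress on the quantum unique ergodicity conjecture. \textit{Bull.\ Amer.\ Math.\ Soc.} \textbf{48} (2011), 211--228.

\bibitem[Sh74]{Sh74} \textsc{Shnirelman,~A.I.}, Ergodic properties of eigenfunctions. \textit{Uspekhi Mat.\ Nauk} \textbf{29} (1974), 181--182.

\bibitem[SV19]{SV19} \textsc{Silberman,~L.} and \textsc{Venkatesh,~A.}, Entropy bounds and quantum unique ergodicity for Hecke eigenfunctions on division algebras. In volume~739 of \textit{Contemp.\ Math.}, Amer.\ Math.\ Soc., Providence, RI, 2019.

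\bibitem[So10]{So10} \textsc{Soundararajan,~K.}, Quantum unique ergodicity for $\SL_2(\Z)\backslash\HH$. \textit{Ann.\ of Math.\ (2)} \textbf{172} (2010), 1529--1538.

\bibitem[ST19]{ST19} \textsc{Soundararajan,~K.} and \textsc{Thorner,~J.}, Weak subconvexity without a Ramanujan hypothesis. \textit{Duke Math.\ J.} \textbf{168} (2019), 1231--1268.

\bibitem[Wa02]{Wa02} \textsc{Watson,~T.C.}, \textit{Rankin Triple Products and Quantum Chaos}, Ph.D.\ thesis, Princeton University, 2002.

\bibitem[We00]{We00} \textsc{Weihrauch,~K.}, \textit{Computable Analysis}, Springer, Berlin, 2000.

\bibitem[Wo01]{Wo01} \textsc{Wolpert,~S.A.}, Semiclassical limits for the hyperbolic plane. \textit{Duke Math.\ J.} \textbf{108} (2001), 449--509.

\bibitem[Ze87]{Ze87} \textsc{Zelditch,~S.}, Uniform distribution of eigenfunctions on compact hyperbolic surfaces. \textit{Duke Math.\ J.} \textbf{55} (1987), 919--941.

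\end{thebibliography}
\end{document}
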